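\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}\newcommand{\Mod}{\on{Mod}}
\newcommand{\Coh}{\on{Coh}}\newcommand{\Tor}{\on{Tor}}
\newcommand{\End}{\on{End}}\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}\newcommand{\Sol}{\on{Sol}}
\newcommand{\Aut}{\on{Aut}}\newcommand{\sgn}{\on{sgn}}
\newcommand{\ori}{\on{or}}\newcommand{\Imm}{\on{Im}}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cQ}{\mathcal Q}
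\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title[The Hitchin system over the real numbers]
{The spectrum of the quantum Hitchin system of $GL_n$
over the real numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantum Hitchin hamiltonians and the Hecke operators act on
half-densities on the moduli space of real vector bundles over a real
curve of genus $\geq 2$. We determine their joint spectrum, in every rank.
It is pure point and simple. It consists of the opers equipped with a flat
pairing between complex conjugate points, whose symmetric part along the
real ovals is the square of a periodic solution. This establishes the
analytic Langlands correspondence over $\RR$ for the split group $GL_n$.
The proof uses a real form of the Drinfeld--Laumon separation of variables.
\end{abstract}

\maketitle

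\subsection*{Introduction}

In \cite{BD}, Beilinson and Drinfeld quantized the Hitchin system of a
curve $C$. They obtained commuting differential operators on the moduli
stack of bundles, whose systems of eigenvalues are the opers on $C$.
In \cite{ER}, Enriquez and Rubtsov proposed to solve the system of $GL_n$
by transporting it to a symmetric power of the curve. They did this for
rank $2$ and a rational curve, where it amounts to Sklyanin's separation of
variables. By \cite{Fr}, the latter is a form of Drinfeld's construction
of automorphic sheaves.

The purpose of a separation of variables is to find the spectrum. To pose
this problem, one takes the points of the moduli space over a local field,
and asks which opers have square-integrable eigenfunctions. This is the
subject of the analytic Langlands correspondence of Teschner \cite{Te} and
Etingof, Frenkel and Kazhdan \cite{EFK1}. Over $\CC$, the expected answer
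is the set of opers with real monodromy. For $PGL_2$ in genus $0$, see
\cite{EFK2,AT}. For $PGL_2$ in any genus, Polishchuk recently proved that
the Hecke operators are compact \cite{Po}.

Over $\RR$, the Hitchin system is a quantum integrable system in the usual
sense, and less is known. Gaiotto and Witten \cite{GW} predicted the
spectrum for curves without real points (see \cite{BK}, Conjecture 7.1).
If $C$ has real points, one also needs a boundary condition along each
oval. For $GL_1$ and, conjecturally, in rank $2$, such conditions are given
in \cite{EFK3}. We know of no description of the spectrum for the split
form in rank $\geq 3$.

In this paper, we find the boundary condition for the split group $GL_n$,
and we prove that it describes the spectrum exactly, for all $n\geq 2$ and
in any genus $\geq 2$ (Theorem \ref{main}). When $n$ is even and $C$ has no
real points, we assume that $C$ has a real theta-characteristic.

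Section \ref{s:an} contains the analysis. We show that the spectrum is pure
point, and that every Hecke eigendistribution on the moduli stack is
square-integrable. In Section \ref{s:nec}, we show that the eigenvalues
satisfy the boundary condition. In Section \ref{s:sov}, we separate
variables and prove multiplicity one. In Section \ref{s:ex}, we construct
enough eigendistributions to account for all solutions of the boundary
condition, and we conclude. The last two steps use the work of Frenkel,
Gaitsgory and Vilonen and the uniqueness of Hecke eigensheaves.
Section \ref{s:rel} discusses the relation with earlier works.

\section{A spectral correspondence}\label{s:main}

\subsection{The operators and their spectrum}

Let $C$ be a smooth, projective, geometrically connected curve over $\RR$,
of genus $g\geq2$, with canonical bundle $K$. Let $n\geq 2$. We fix a line
bundle $\eta$ over $\RR$ with $\eta^2\simeq K^{n-1}$. It exists if $n$ is
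odd or if $C(\RR)\neq\emptyset$.

A line bundle $N$ on a real stack $Y$ defines a line bundle $|N|$ and a
sign local system $\sgn N$ on $Y(\RR)$. We set $\ori_Y=\sgn K_Y$. We write
$\lambda=\det R\Gamma(C,-)$. We denote by $C^{(e)}_\circ\subset C^{(e)}$
the locus of multiplicity-free divisors, and by $\eta^{(e)}$ the norm of
$\eta$ to $C^{(e)}$.

\medskip\noindent{\it (a) Half-densities.}
Let $\Bun=\sqcup_d\Bun^d$ be the stack of rank $n$ bundles on $C$, and set
$\Omega=|K_{\Bun}|^{1/2}$. Let $M_d$ be the manifold of geometrically
stable bundles of degree $d$ on the real curve $C$. We denote by $\cH_d$
the Hilbert space of complex half-densities on $M_d$.

A {\it chart} is a smooth morphism $u:U\to\Bun$ from a real variety. An
{\it automorphic distribution} is a collection of generalized sections of
$u^*\Omega$ on the $U(\RR)$, compatible with smooth morphisms of charts.
We will see that any element of $\cH_d$ defines one (Lemma \ref{L2}).

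\medskip\noindent{\it (b) The quantum Hitchin system.}
An {\it oper} is a differential operator
$L:\eta^{-1}\to\eta^{-1}\otimes K^n$ on $C_\CC$, of order $n$ and with
symbol $1$. We denote by $V_L$ its local system of solutions. The algebra
$A$ of polynomial functions on the affine space of opers acts on half-forms
on $\Bun$ (see Section \ref{ss:BD}), hence on automorphic distributions.
Let $\cE^d_L$ be the space of automorphic distributions $\psi$ on $\Bun^d$
such that $a\psi=a(L)\psi$ for all $a\in A$.

\medskip\noindent{\it (c) Hecke operators.}
Let $\Mod^e$ be the stack of inclusions $E\subset E^+$ of rank $n$ bundles
such that $T=E^+/E$ has length $e$. The projections $p,p^+$ to $E,E^+$ are
smooth and proper. Let $D\in C^{(e)}$ be the divisor of $T$. We have
$$
K_p=\lambda(T\otimes E^{+*}\otimes K),\quad
K_{p^+}=\lambda(T\otimes E^*)^{-1},\quad
K_{C^{(e)}}=\lambda(K|_D)=\lambda(\mathcal O(D)|_D)^{-1}.
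$$
For a bundle $F$ of rank $r$, $\lambda(T\otimes F)$ is the product of
$\lambda(T)^r$ by the norm of $\det F$ along $D$. Therefore
\begin{equation}\label{sq}
K_{\Mod^e}^2\simeq p^*K_{\Bun}\otimes p^{+*}K_{\Bun}\otimes
(K_{C^{(e)}}\otimes\eta^{(e)})^2 .
\end{equation}
So for $D\in C^{(e)}_\circ(\RR)$, a half-density $\psi$ can be integrated
over the compact manifold of real $E^+$ with given $E$ and $D$:
$$
(H_D\psi)(E)=\int\psi(E^+)\ \in\ \Omega_E\otimes|\eta^{(e)}|_D^{-1}.
$$
These are the Hecke operators of \cite{EFK1}. They act on automorphic
distributions. The isomorphism (\ref{sq}) is built from the restrictions of
$E,E^+$ to a neighborhood of $D$. Hence for disjoint $D,D'$, we have
$H_{D+D'}=H_DH_{D'}$, and $H_D$ commutes formally with the transpose of
$H_{D'}$. It also commutes with tensoring by line bundles.

\medskip\noindent{\it (d) Balanced opers.}
A {\it balancing} of $L$ is a nonzero pair $b=(\beta,B)$, where:

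(1) $\beta$ is a section of $V_L\otimes\sgn\eta$ on $C(\RR)$, that is, a
section of $|\eta|^{-1}$ killed by $L$;

(2) $B$ is a flat family of tensors $B_x\in V_{L,x}\otimes V_{L,\bar x}$,
for $x\in C(\CC)-C(\RR)$, such that $B_{\bar x}$ is the transpose of $B_x$;

(3) at each real point, the limits $B$ and $B^t$ from the two sides of the
oval satisfy
\begin{equation}\label{bal}
B+B^t=2\,\beta\otimes\beta .
\end{equation}
The balancings $(\beta,B)$ and $(t\beta,t^2B)$, $t\in\CC^\times$, are called
equivalent. For a multiplicity-free real divisor
$D=\sum_ix_i+\sum_j(z_j+\bar z_j)$, with $x_i$ real, we set
$$
b_D=\bigotimes_i\beta_{x_i}\otimes\bigotimes_jB_{z_j}
\in V_D\otimes\sgn\eta^{(e)}_D,\qquad V_D=\bigotimes_{x\in D}V_{L,x}.
$$
Evaluating the solutions at the points of $D$, we get
$\Phi_b(D)=\prod_i\beta(x_i)\prod_jB(z_j,\bar z_j)$, a section of
$|\eta^{(e)}|^{-1}$.

Let $P_d$ be the set of pairs $(L,b)$ of an oper and an equivalence class of
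balancings, where we require $\beta\neq0$ if $d$ is odd.

\begin{thm}\label{main}
1) The space $\cH_d$ is an orthogonal Hilbert sum of lines $\cH_d(L,b)$,
indexed by $(L,b)\in P_d$.

2) For any oper $L$, the space $\cE^d_L$ is the sum of the lines
$\cH_d(L,b)$, which are finite in number. In particular, every
eigendistribution of the Hitchin hamiltonians is square-integrable.

3) Each class of balancings has a representative $b$ for which there are
unit vectors $\psi_d\in\cH_d(L,b)$ such that
$$
H_D\psi_{d+e}=\Phi_b(D)\,\psi_d
$$
for all $d,e$ and $D\in C^{(e)}_\circ(\RR)$. Here we set $\psi_d=0$ if
$(L,b)\notin P_d$.
\end{thm}

The definition of a balancing contains no nondegeneracy condition, for the
following reason.

\begin{lemma}\label{nondeg}
The local system $V_L$ is irreducible. For any balancing, $B$ is
nondegenerate.
\end{lemma}

{\em Proof.} The Wronskian of a local subsystem of rank $r$ is a nonzero
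section of a line bundle of degree $-r(n-r)(g-1)$. So $r=0$ or $n$.

View $B$ as a bilinear form on $V_L^*$. If $B(v,-)=0$ at a real point, then
(\ref{bal}) gives $\beta(v)=0$, and then $B^t(v,-)=0$. So the left kernels
of the $B_x$ glue along the ovals to a local subsystem of $V_L^*$. It is
proper, since $B=0$ would imply $\beta=0$. Hence it is zero.
\hfill\qed

\subsection{The Beilinson--Drinfeld theorem}\label{ss:BD}

The line bundle
$$
\cK=\lambda(E)^n\otimes\lambda(\det E)^{-1}\otimes\langle\det E,\eta\rangle,
$$
where $\langle\,,\rangle$ is the Deligne pairing, is a square root of
$K_{\Bun}$ over $\RR$. So $\Omega=\cK\otimes\sgn\cK$ on real points. The
formulas of (c) give
\begin{equation}\label{root}
p^{+*}\cK\simeq p^*\cK\otimes K_p\otimes(K_{C^{(e)}}\otimes\eta^{(e)})^{-1}.
\end{equation}
The square of (\ref{root}) agrees with (\ref{sq}) up to a nonzero constant
on each component. These constants will play no role.

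Let $\cM=\cK^{-1}\otimes\cD_\cK$, where $\cD_\cK$ is the sheaf of
differential operators on $\cK$. We use the following results of
\cite{BD}, Sections 3.3, 5.1 and 5.2. For the assertion about generators,
see the proof of Theorem 1.18 of \cite{EFK1}.

\begin{thm}\label{BD}
The algebra $A$ acts on $\cK$ by global differential operators. Let $\cV$ be
the $\cD$-module on $C$ of the universal oper equation, with coefficients in
$A$. The Hecke functor $(D,p)_*p^{+*}$ of $\Mod^1$ takes $\cM$ to
$\cV\boxtimes_A\cM$. This isomorphism is $A$-linear, and takes the section
defined by (\ref{root}) to the product of the generators. The module
$\Delta_L=\cM\otimes_A\CC_L$ is a Hecke eigensheaf with eigenvalue
$\sigma=V_L^*$. Its characteristic cycle is the zero fiber of the Hitchin
map.
\end{thm}

These results are stated there for semisimple groups. The case of $GL_n$
follows by pull-back along $\Bun\to\Bun_{PGL_n}\times\on{Pic}$, on adjoining
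to the hamiltonians the invariant vector fields of $\on{Pic}$.

An automorphic distribution is a $\cD$-linear map from $\cM$ to
distributions twisted by $\sgn\cK$. Integration along the real fibers of
$(D,p)$ turns it into such a map for the Hecke transform of $\cM$. Applying
Theorem \ref{BD} at each point of $D$, we obtain:

\smallskip\noindent
{\it $(*)$ On automorphic distributions, $H_D$ commutes with $A$, and
$H_D\psi$ satisfies the universal oper equation with respect to each point
of $D$.}

\section{Square-integrability}\label{s:an}

Fix a non-real point $x_0$, and identify $E$ with $E(x_0+\bar x_0)$. Then $d$
runs over $\ZZ/2n$, and we set $\cH=\oplus_{d\in\ZZ/2n}\cH_d$.

\subsection{Test sections}

A {\it test section} on a chart $U$ is a continuous, compactly supported
section $\varphi$ of $|K_U|\otimes u^*\Omega^{-1}$ on $U(\RR)$. Smooth test
sections pair with automorphic distributions. Integrating $\varphi$ along the
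fibers of the map from the stable locus $U^s(\RR)$ to $M_d$, we get a
half-density $\iota\varphi$. The next lemma shows that this integral converges
almost everywhere. Statements of this type were conjectured by Braverman and
Kazhdan \cite{BK}.

\begin{lemma}\label{L2}
For any test section $\varphi$, we have $\iota|\varphi|\in\cH$.
\end{lemma}

{\em Proof.} We may assume that $K_U^2\otimes u^*K_{\Bun}^{-1}$ has a
generator $\omega$. Let $Y$ be the fiber square of $U^s$ over the moduli
space of stable bundles. Then $\omega\boxtimes\omega$ is a section of $K_Y^2$.
Up to a constant, $\|\iota|\varphi|\|^2$ is bounded by the integral of
$|\omega\boxtimes\omega|^{1/2}$ over the part of $Y(\RR)$ above a compact
subset of $U(\RR)^2$. Embed $Y$ as a dense open subset of a smooth variety
$\bar Y$, proper over $U\times U$. It suffices to show that
$\omega\boxtimes\omega$ is regular on $\bar Y$.

Let $R$ be the local ring of a boundary divisor of $\bar Y_\CC$, with
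uniformizer $t$. The two maps to $U$ give bundles $E',E''$ on $C_R$ with
isomorphic generic fibers. We may assume $E'\subset E''$. Set
$E_j=E'\cap t^jE''$. These sheaves are reflexive, hence locally free. We have
$E_0=E'$, and $E_m\simeq E''$ for some $m\geq1$. Each $G_j=E_j/E_{j+1}$ has
projective dimension $\leq 1$, so it is a vector bundle on the special fiber.
Let $r_j$ be its rank, and set
$$
\gamma=(g-1)\sum_jr_j(n-r_j).
$$
If $\gamma=0$, then $E'\simeq E''$. So $\on{Spec}R$ maps to the smooth space
$(U\times_{\Bun}U)/\mathbb G_m$, on which $\omega\boxtimes\omega$ is regular.
Assume now $\gamma\geq1$.

Set $P_j=\End E_j\cap\End E_{j+1}$, and consider the complex of sheaves
$$
\cA=\Big[\bigoplus_{0\leq j<m}P_j\longrightarrow
\bigoplus_{0<j<m}\End E_j\Big]
$$
in degrees $0,1$, whose differential is the difference of consecutive terms.
At the generic point of the special fiber, $E_j$ is a sum of lattices
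$t^{\max(0,j-\lambda_a)}\mathcal O$. Each matrix entry of $\End E_j$ is then
monotonic in $j$, so the differential is onto there. Hence its cokernel has
finite support, and $H^2(\cA)=0$. Also $H^0=R$ for $\cA$, $P_j$ and $\End E_j$.
Write $\delta=\det H^1=(\det R\Gamma)^{-1}$ for these objects. All the
$\delta$'s are lattices in one line over the fraction field.

Set $F_j=E_{j+1}/tE_j$. The quotients of $\End E_j$ and $\End E_{j+1}$ by $P_j$
are $F_j^*\otimes G_j$ and $G_j^*\otimes F_j$. The sum of their Euler
characteristics is $-2r_j(n-r_j)(g-1)$. Therefore
\begin{equation}\label{delta}
\delta(\cA)^2=t^{2\gamma}\,\delta(\End E')\,\delta(\End E'').
\end{equation}

Let $\Theta$ be the free module of $\CC$-derivations of $R$ preserving $(t)$.
Locally on $C_R$, such a derivation lifts to each pair $E_{j+1}\subset E_j$.
This gives a Kodaira--Spencer map $\Theta\to H^1(\cA)$, and so a map
$$
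\Theta\to N=T_U\times_{H^1(\End E')}H^1(\cA)\times_{H^1(\End E'')}T_U .
$$
It is generically bijective, so $\det\Theta\subset\det N$. The maps from $T_U$
are onto, since $u$ is smooth. By (\ref{delta}), $\omega\boxtimes\omega$ takes
$(\det N)^2$ to $t^{2\gamma}R$. So it has order $\geq2\gamma-2\geq0$ along the
divisor. \hfill\qed

\subsection{Contraction of very unstable bundles}

We will consider linear operators from test sections supported in a compact
subset of one chart to test sections on another chart. Such an operator is
called:

$\bullet$ {\it regular} if it is continuous for each $C^r$ norm, and its
transpose preserves absolutely continuous measures;

$\bullet$ {\it neutral} if it preserves $\iota$ and, on smooth sections, the
pairing with each automorphic distribution;

$\bullet$ {\it elementary} if it has the form
$\varphi\mapsto pr_{2*}(\rho\cdot pr_1^*\varphi)$, where the kernel $\rho$ is a
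smooth, compactly supported density along the fibers of $pr_1$ on
$(U\times_{\Bun}U')(\RR)$.

Elementary operators are regular, and are closed under composition. One is
neutral if $\rho$ has fiber integrals $1$ over the given compact set. By such a
{\it transfer}, test sections can be moved into any open set which meets all
the isomorphism classes occurring in this compact set.

Let $a(E)$ be the area between the Harder--Narasimhan polygon of $E$ and its
chord. Choose $a_0\geq0$ such that if $a(E)>a_0$, two consecutive slopes of $E$
differ by more than $2g-2$. Let $\cU$ be the open substack $\{a\leq a_0\}$; it is
of finite type. After a fixed twist, each real bundle of $\cU$ contains
$\mathcal O^n$. So $\cU(\RR)$ is covered by the real points of finitely many
projective Quot schemes. We can therefore fix a chart $U_0$ and a relatively
compact open set $O\subset U_0(\RR)$ which meets all isomorphism classes of
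$\cU(\RR)$.

The geometry in the next lemma is that of the contractive substacks of
Drinfeld and Gaitsgory \cite{DG}.

\begin{lemma}\label{contr}
Let $\Gamma$ be a compact set of real points of a chart, let $r\geq0$ and
$\epsilon>0$. On test sections supported in $\Gamma$, there are regular
operators $G,T$, with values supported in a compact subset of $O$, such that:

(i) $G+T$ is neutral;

(ii) $G$ is elementary, with kernel supported over $\cU$;

(iii) $T$ has norm $<\epsilon$ for the $C^0$ and $C^r$ norms.
\end{lemma}

{\em Proof.} We use induction on $a=\max_\Gamma a(E)$. If $a\leq a_0$, we take a
transfer for $G$, and $T=0$. Otherwise, by a partition of unity and the induction
hypothesis, we may work near a bundle $E$ with $a(E)=a$. A gap $>2g-2$ gives a
splitting $E=E_1\oplus E_2$, where $E_1$ has the larger slopes. Let $n_i,d_i$ be
the ranks and degrees. Set $\nu=n_2d_1-n_1d_2$ and $\gamma=n_1n_2(g-1)>0$.

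Take a smooth cover of a neighborhood of $(E_1,E_2)$ in the stack of pairs of
bundles, on which the two polygons do not increase. There
$\Hom(E_1,E_2)=\Ext^1(E_2,E_1)=0$. Let $N$ be the total space of the bundle
$\Ext^1(E_1,E_2)$, of rank $\nu+\gamma$. It is a chart of $\Bun$, and we transfer
our test sections to it. Off the zero section, the area is $<a$. Indeed, if an
extension has the same polygon as $E$, then its Harder--Narasimhan subbundle of
rank $n_1$ maps isomorphically to the quotient $E_1$.

The extensions $v$ and $tv$ are isomorphic bundles. By Riemann--Roch, the
corresponding $\mathbb G_m$ acts on $K_{\Bun}^{-1}$ with weight
$(\nu+\gamma)+(\nu-\gamma)=2\nu$. So automorphic distributions on $N$ are
homogeneous of degree $-\nu$, and the operator
$$
\varphi(v)\,dv\mapsto t^\gamma\varphi(tv)\,dv
$$
is neutral for $t>0$. Choose a metric on $N(\RR)$ and a function $\rho\geq0$ in
$C_c^\infty(\RR_{>0})$ with $\int\rho\,dt/t=1$. Set
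$\chi(x)=\int_x^\infty\rho\,dt/t$ and $\chi_s(v)=\chi(|v|/s)$. Then
$$
\varphi=\chi_s\varphi+\int_s^\infty\rho(|v|/t)\,\varphi\,\frac{dt}t .
$$
Rescale the first term by $s$ and the integrand by $t$. The first term becomes
$O(s^\gamma)$ in each $C^r$ norm. Letting $s\to0$, we find that the regular
operator
$$
(J\varphi)(v)=\rho(|v|)\int_0^\infty\varphi(tv)\,t^{\gamma-1}dt
$$
is neutral. Its values are supported in a fixed compact set off the zero section.
Moreover, $\varphi\mapsto J(\chi_s\varphi)$ has norm $O(s^\gamma)$ for the $C^0$
and $C^r$ norms.

Compose the last operator with a fixed neutral operator into $O$, given by the
induction hypothesis. For $s$ small, the result has norms $<\epsilon/2$, and we
include it in $T$. Fix such an $s$, and apply the induction hypothesis to
$(1-\chi_s)\varphi$, with a sufficiently small bound. \hfill\qed

\subsection{Collisions of points}

\begin{lemma}\label{coll}
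Let $\psi$ be an automorphic distribution.

1) If $H_{x+\bar x}\psi=0$ for all non-real $x$, then $\psi=0$.

2) Let $x$ be a real point and $\varphi$ a smooth test section. For $D=x_1+x_2$ real
and close to $2x$, set $\Delta=(x_1-x_2)^2$ in a real coordinate. Then
$$
\langle H_D\psi,\varphi\rangle=f_1(D)+\max(-\Delta,0)^{1/2}f_2(D),
$$
where $f_1,f_2$ are smooth on $C^{(2)}(\RR)$.
\end{lemma}

{\em Proof.} Let $\Tor^e$ be the stack of torsion sheaves of length $e$. Near the
divisor $nx+n\bar x$ (resp., $2x$), its real points form the quotient
$\mathfrak g/G$, with $G=GL_n(\CC)$ (resp., $GL_2(\RR)$). The map $D$ is the
characteristic polynomial.

Let $\varphi$ be defined on $U$. The morphism
$(T,p^+):U\times_{\Bun}\Mod^e\to\Tor^e\times\Bun$ is smooth. Choose a smooth,
properly supported probability density on the $G$-torsor of bases of $T$. Then
integrate $\psi(E^+)\varphi$ along the fibers of the map to $\mathfrak g$. We get a
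smooth density $h$ on $\mathfrak g$, with support proper over the space of divisors.
Its direct image is $\langle H_D\psi,\varphi\rangle$.

In case 1), the regular orbital integrals of $h$ near $0$ vanish. Harish-Chandra's
limit formula \cite{HC} gives $h(0)=0$. Over $0\in\mathfrak g$, we have
$E^+=E(x+\bar x)$. So $h(0)$ is the pairing of a translate of $\psi$ with $\varphi$,
multiplied by a fixed positive smooth function. Hence $\psi=0$.

In case 2), write $\Delta=u^2+v^2-w^2$ on $\mathfrak{sl}_2(\RR)$, the trace being a
parameter. After averaging in the $(u,v)$-plane, $h=k(u^2+v^2,w)$, with $k$ smooth and
compactly supported on $\RR^2$. The direct image is
$\pi\int_{w^2\geq-\Delta}k(\Delta+w^2,w)\,dw$, which has the stated form. \hfill\qed

\subsection{The spectral decomposition}

We use Krein's theorem \cite{Kr}. Let a Banach space be continuously and densely
embedded in a Hilbert space. A symmetric operator which is bounded (resp., compact) on
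the Banach space is then bounded (resp., compact) on the Hilbert space.

\begin{prop}\label{spec}
1) The $H_D$ are commuting bounded normal operators on $\cH$, and $\cH$ is the Hilbert
sum of their joint eigenspaces, which are finite-dimensional.

2) Any finite-dimensional space of automorphic distributions which is stable under the
$H_D$ is contained in $\cH$.
\end{prop}

{\em Proof.} 1) Let $C_0(O)$ be the completion, for the sup norm, of the test sections
supported in $O$. Let $X=\iota C_0(O)$, with the quotient norm. By Lemmas \ref{L2} and
\ref{contr}, $X$ is continuously embedded in $\cH$ and contains $\iota\varphi$ for each
test section $\varphi$. In particular it is dense.

The transpose $H_D^t$ acts on test sections: it pulls $\varphi$ back to the fiber of
$U\times_{\Bun}\Mod^e$ over $D$, which is a chart via $p^+$. The same holds for $H_D$,
with $p$ and $p^+$ exchanged. By Lemma \ref{contr} and Fubini's theorem, both operators
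are bounded on $X$, locally uniformly in $D$. Krein's theorem for $H_D^tH_D$ gives the
same on $\cH$. They are strongly continuous in $D$, as one sees on smooth test sections.
So the commutation relations for disjoint divisors extend to all divisors.

Let $f$ be a smooth, compactly supported real density on $C^{(e)}_\circ(\RR)$ with values
in $|\eta^{(e)}|$, and set $H_f=\int fH_D$. For $\varphi$ supported in $O$, $H_f^t\varphi$
is the test section $f\varphi$ on the chart $U_0\times_{\Bun}\Mod^e$. Apply Lemma
\ref{contr} to it. We get regular operators $G,T$ on $C_0(O)$ such that $G+T$ represents
$H_f^t$, and $T$ is as small as we like for the $C^0$ and $C^r$ norms.

Take $e$ so large that $\Ext^1(E,E^+)=0$ whenever $E$ is in $\bar O$ and $E^+$ is in
$\cU$. On this locus, the map
$$
U_0\times_{\Bun}\Mod^e\times_{\Bun}U_0\to U_0\times U_0
$$
is an open subset of the vector bundle $\Hom(E,E^+)$, so it is a submersion. Therefore
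$G$ has a smooth kernel. It follows that $H_f^t$ is compact on $X$. By Krein's theorem,
$H_f$ is compact on $\cH$.

By Lemma \ref{coll}, no nonzero vector is killed by all the $H_f$ of a given even degree.
The spectral theorem now gives 1).

2) We may assume that the given space $W$ is a generalized joint eigenspace. By Lemma
\ref{coll}, its eigenvalue on $H_{x+\bar x}$ is nonzero for $x$ in a nonempty open set. So
there is an $f$ of large degree such that $H_f$ has a single eigenvalue $\mu\neq0$ on $W$.
Let $\Lambda$ be the inverse of $H_f$ on $W$. Let $r$ bound the orders of the elements of
$W$ near $\bar O$. Choose $G,T$ as above with $\|T\|\cdot\|\Lambda\|<1$, for both norms.

For $\psi\in W$ and $\varphi$ smooth, we have
$\langle\psi,\varphi\rangle=\langle\Lambda\psi,G\varphi+T\varphi\rangle$. Iterating, we get
$$
\langle\psi,\varphi\rangle=\sum_{j\geq0}\langle\Lambda^{j+1}\psi,GT^j\varphi\rangle .
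$$
Each term is an absolutely continuous measure on $O$, and the series converges in total
variation. So $\psi$ is an integrable function on $O$. The stable locus has full measure,
so $\langle\psi,\varphi\rangle$ depends only on $\iota\varphi$. Since $\psi$ is determined
by its restriction to $O$, we get $W\subset X^*$.

By Riesz's theory, the multiplicity of $\mu$ for $H_f$ on $X^*$ equals its multiplicity for
$H_f^t$ on $X$. The latter is at most its multiplicity on $\cH$. As $\cH\subset X^*$, the
generalized eigenspaces of $H_f$ in $\cH$ and $X^*$ coincide. \hfill\qed

\section{From eigenvectors to balanced opers}\label{s:nec}

\begin{prop}\label{nec}
Each joint eigenspace of the $H_D$ in $\cH$ is contained in $\oplus_d\cE^d_L$ for some oper
$L$. Its eigenvalue is $\Phi_b$ for a balancing $b$ of $L$.
\end{prop}

{\em Proof.} Let $\Phi$ be the eigenvalue. By Proposition \ref{spec}, 2), the eigenspace
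contains all automorphic distributions with this eigenvalue. By $(*)$, it is stable under $A$.
So it contains an eigenvector of $A$, with some eigenvalue $L$. Applying $(*)$ to this vector,
we see that $\beta(x)=\Phi(x)$ and $B(z,\bar z)=\Phi(z+\bar z)$ are killed by $L$ in each
variable. By Lemma \ref{coll}, 1), $B\neq0$.

Near a double real point, $\Phi$ equals $\beta(x_1)\beta(x_2)$ for $\Delta>0$ and $B(x_1,x_2)$
for $\Delta<0$, where $\Imm x_1>0$. The symmetric part of $B$ is analytic on $C^{(2)}$, and its
antisymmetric part is $\Delta^{1/2}$ times an analytic function. By Lemma \ref{coll}, 2), the
symmetric part has the same Taylor series as $\beta(x_1)\beta(x_2)$. This is (\ref{bal}), and
$\Phi=\Phi_b$ by multiplicativity.

Now let $\psi$ be any vector of the eigenspace. Write the universal oper locally as
$\partial^n+\sum_{k=1}^n\hat t_k(z)\partial^{n-k}$, and let $t_k$ be the coefficients of $L$.
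By $(*)$,
$$
\sum_k\partial_z^{n-k}B(z,\bar z)\,\big(\hat t_k(z)-t_k(z)\big)\psi=0 .
$$
Apply $\partial_{\bar z}^j$ for $0\leq j<n$. The matrix
$(\partial_z^i\partial_{\bar z}^jB)_{0\leq i,j<n}$ is invertible by Lemma \ref{nondeg}. So
$\hat t_k(z)\psi=t_k(z)\psi$, and the $\hat t_k(z)$ generate $A$. \hfill\qed

\section{Separation of variables and multiplicity one}\label{s:sov}

\subsection{Real solutions of a sheaf}\label{ss:sol}

Let $Y$ be a smooth real stack, with a sign local system $\varepsilon$ on $Y(\RR)$. For a
constructible complex $F$ on $Y(\CC)$, we set
$$
\Sol(Y,F)=\Hom(F|_{Y(\RR)},\varepsilon[\dim Y]).
$$
Suppose that $F$ is the perverse de Rham complex of a regular holonomic $\cD$-module. By
Kashiwara's theorem \cite{Ka}, $\Sol(Y,F)$ is then the space of $\cD$-linear maps from this
module to $\varepsilon$-twisted distributions on $Y(\RR)$. We need three formal properties.

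\medskip\noindent{\it (a) Degrees.}
Let $F\in{}^pD^{\leq0}$. On a stratum of dimension $s$, it lies in degrees $\leq-s$, while the
$!$-restriction of $\varepsilon[\dim Y]$ to the real points of the stratum lies in degree $-s$. So
the sheaf $R\mathcal Hom(F|_{Y(\RR)},\varepsilon[\dim Y])$ lies in degrees $\geq0$. Hence solutions
glue, and they are unchanged by a smooth pull-back with nonempty connected real fibers. For the
same reason, $\Sol(Y,F)=0$ if $F\in{}^pD^{\leq-1}$.

\medskip\noindent{\it (b) Restriction.}
We say that $F\in{}^pD^{\leq0}$ has {\it top} $G$ if $G$ is the only simple perverse sheaf with
$\Hom(F,G)\neq0$. Let $j$ be an open embedding with $j^*G\neq0$. Then the cone of $j_!j^*F\to F$
lies in ${}^pD^{\leq-1}$, so the restriction of solutions along $j$ is injective. Moreover, $j^*F$
has top $j^*G$. Indeed, a simple quotient $G'$ of $j^*F$ gives a nonzero map $F\to{}^pj_*G'$, whose
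image restricts to $G'$ and has $G$ as a quotient.

\medskip\noindent{\it (c) Integral transforms.}
Let $Y\stackrel{a}{\leftarrow}Z\stackrel{a'}{\to}Y'$ be real morphisms, with $a$ smooth and
representable. Let $S$ be a regular function on $Z$, defined over $\RR$. Fix an isomorphism
$a'^*\varepsilon'\simeq a^*\varepsilon\otimes\ori_a$. Set
$$
\mathsf K(F)=a_!(a'^*F\otimes\CC_{\{\Imm S\geq0\}})[\dim Z-\dim Y'].
$$
Restriction to $Z(\RR)$, followed by integration along the real fibers of $a$, gives a map
$\Sol(Y',F)\to\Sol(Y,\mathsf KF)$. By base change, these maps are compatible with composition of
correspondences, and with replacing $Z$ by an open substack. For the Hecke correspondence and $S=0$,
this map is the Hecke integral, read on de Rham complexes.

If $Y,Y'$ are dual vector bundles and $S$ is the pairing, then $\mathsf K$ is the Fourier--Sato
transform. In this case the map on solutions is bijective. Indeed, by duality we must compare the
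cohomologies with compact support of the real fibers. For a complex vector $v$, the set of real $\xi$
with $\Imm\langle v,\xi\rangle\geq0$ is a closed half-space unless $v$ is real. A closed half-space has
no cohomology with compact support, so only the real $v$ contribute.

\subsection{The Drinfeld--Laumon construction}

Fix $L$, and let $\sigma=V_L^*$. Write $d=e+n(n-1)(g-1)$; then $e$ has the parity of $d$. By
periodicity, we may assume that $e$ is large.

Let $\Coh'_k$ be the stack of injections $K^{k-1}\to M_k$, where $M_k$ is a coherent sheaf of rank $k$
and degree $e+k(k-1)(g-1)$. Equivalently, $\Coh'_{k+1}$ is the stack of extensions of a sheaf $M_k$ by
$K^k$. Let $Y_k\subset\Coh'_k$ be the open substack where $M_k$ is locally free. So $Y_1=C^{(e)}$, and we
have a projection $\pi:Y_n\to\Bun^d$. Let $Y_{k+1}^\sat\subset Y_{k+1}$ be the open substack where the
quotient $M_k$ is also locally free, and set $Y_1^\sat=Y_1$.

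Locally on the stack of sheaves $M_k$, we can write $\Coh'_{k+1}=A^1/A^0$ for a map of vector bundles
$A^0\to A^1$. By Serre duality, the kernel of $A^{1*}\to A^{0*}$ is the space of all maps
$K^{k-1}\to M_k$. The Fourier transform on $A^1$ is therefore an exact equivalence between
$\mathbb G_m$-equivariant sheaves on this space and on $\Coh'_{k+1}$.

Let $\cL$ be Laumon's sheaf on $\Tor^e$ \cite{La}. It is the $\mathfrak S_e$-invariant part of the direct
image of $\sigma^{\boxtimes e}$ from the stack of torsion sheaves with a complete flag. Let $F_1$ be the
pull-back of $\cL[e]$ to $\Coh'_1$. Its restriction to $Y_1$ is $\sigma^{(e)}[e]$. Let $F_{k+1}$ be the
Fourier transform of the extension by zero of $F_k$.

Let $\cC_k$ be the open substack of sheaves $M_k$ with no nonzero map to a fixed real line bundle of large
degree. Over $\cC_k$, the maps $K^{k-1}\to M_k$ form a vector bundle.

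\begin{thm}[\cite{FGV}, Sections 3--9, and \cite{Ga}]\label{FGV}
There is a Hecke eigensheaf $\Aut_\sigma$, which is a simple perverse sheaf on each component of $\Bun$, with
the following properties for large $e$.

1) For $k<n$, the extension by zero of $F_k$ to the above vector bundle over $\cC_k$ is a simple perverse
sheaf.

2) On $Y_n$, we have $F_n\simeq\pi^*\Aut_\sigma[\dim Y_n-\dim\Bun]$.

3) On $\Bun^d$, $\Aut_\sigma$ is extended by zero from $\cC_n$.
\end{thm}

In characteristic $0$, this is a statement about regular $\cD$-modules. We have applied the de Rham functor,
which commutes with the Fourier transform of equivariant modules \cite{Br}.

By the geometric Langlands theorem, the Hecke eigensheaves with a given irreducible eigenvalue are the
multiples of one of them (\cite{GR}, Section 6.1). So $\Delta_L$ is a multiple of $\Aut_\sigma$. Its
characteristic cycle has a component of multiplicity one, since the Hitchin map is smooth along the Hitchin
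section. Therefore $\Delta_L\simeq\Aut_\sigma$.

Over $\cC_n$, the real fibers of $\pi$ are connected. Taking $\varepsilon=\sgn\cK$, we get
\begin{equation}\label{ident}
\cE_L^d=\Sol(\Bun^d,\Aut_\sigma)=\Sol(Y_n,F_n).
\end{equation}
This space is finite-dimensional, because $\cC_n\cap\Bun^d$ is of finite type.

\subsection{The separation map}

\begin{lemma}\label{top}
The complex $F_k$ has a top on $Y_k$. This top is nonzero on the part of $Y_k^\sat$ lying over $\cC_k$.
\end{lemma}

{\em Proof.} First, $F_k$ itself is nonzero on this part. This is clear for $k=1$. Assume it for $k$. On the
open substack $\{M_k\in\cC_k\}$ of $\Coh'_{k+1}$, the sheaf $F_{k+1}$ is simple. Its support is irreducible,
and meets both $Y_{k+1}^\sat$ and $\{M_{k+1}\in\cC_{k+1}\}$. So it meets their intersection.

We now use descending induction. For $k=n$, $F_n$ is the extension by zero of a simple sheaf over $\cC_n$, so the
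lemma holds. Assume it for $k+1$. By \ref{ss:sol} (b), $F_{k+1}$ has a top on $Y_{k+1}^\sat$, which is nonzero
over $\cC_k$. By Fourier transform, the same is true of the extension by zero of $F_k|_{Y_k}$. This extension has
no quotient supported on the zero section. So $F_k$ has a top on $Y_k$, which is nonzero over $\cC_k$. There it
must be equal to the simple sheaf $F_k$. \hfill\qed

\medskip

Let $c_{k+1}$ be a solution of $F_{k+1}$ on $Y_{k+1}$. Restrict it to the part of $Y_{k+1}^\sat$ over $\cC_k$, and
take its Fourier transform. We get a solution $c_k$ of $F_k$ on the part of $Y_k$ over $\cC_k$. Here the sign
system on $Y_{k+1}^\sat(\RR)$ comes from the stack of bundles $M_k$, and we multiply it by
$\sgn\lambda(M_k\otimes K^{1-k})$ to get the sign system on $Y_k(\RR)$.

The solution $c_k$ extends to $Y_k$. Indeed, an extension is unique by Lemma \ref{top}, so we may work locally and
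write $Y_{k+1}^\sat=A^1/A^0$. Pull $F_{k+1}$ and $c_{k+1}$ back to $A^1$, and take their Fourier transforms. We get
the $!$-direct image of $F_k$ under the embedding $Y_k\to A^{1*}$, together with a solution. This is the same as a
solution of $F_k$ on $Y_k$. Over $\cC_k$, where $A^1$ splits locally as $A^0\oplus(A^1/A^0)$, it equals $c_k$ up to a
nonzero constant depending only on the rank of $A^0$.

By Lemma \ref{top}, each map $c_{k+1}\mapsto c_k$ is injective. Composing them, we obtain an injection
$$
W_e:\cE_L^d\to\Sol(C^{(e)}_\circ,\sigma^{(e)}[e]).
$$
An element of the right side is a flat family of tensors in $V_D$, for $D\in C^{(e)}_\circ(\RR)$, twisted by a sign
system. In what follows, $\pm$ denotes signs which do not depend on the solution.

\begin{lemma}\label{equiv}
Let $D'\in C^{(e')}_\circ(\RR)$. There is an automorphism $\alpha_{e,D'}$ of $V_{D'}$ with the following property. If
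$\psi=(\psi_d)$ is a Hecke eigenvector with oper $L$ and eigenvalue $\Phi_b$, then for $D$ disjoint from $D'$,
$$
W_{e+e'}(\psi_{d+e'})(D+D')=\pm\,W_e(\psi_d)(D)\otimes\alpha_{e,D'}(b_{D'}).
$$
\end{lemma}

{\em Proof.} We mark with $+$ the objects of degree $e+e'$. Let $c_k,c_k^+$ be the solutions attached to
$\psi_d,\psi_{d+e'}$. Let $\mathsf H_k$ be the transform from $Y_k^+$ to $Y_k$ defined by the modifications
$M_k\subset M_k^+$ with divisor $D'$, the section being kept fixed. Let $Y'_k\subset Y_k$ be the open substack where the
section vanishes at no point of $D'$. We construct, by descending induction, isomorphisms
$$
\mu_k:\mathsf H_kF_k^+\to\sigma_{D'}\otimes F_k\quad\text{on }Y'_k,
$$
independent of $\psi$, which identify $\mathsf H_kc_k^+$ with $b_{D'}\otimes c_k$.

For $k=n$, we pull back the Hecke isomorphism of Theorem \ref{BD}. When $D'$ varies, the two solutions are $\cD$-linear maps
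which agree on the generator, by the eigenvalue equation. So they are equal.

Assume $\mu_{k+1}$ is given, and restrict it to $Y_{k+1}^\sat$. Let $\mathsf H^\circ$ be defined by the open part of the
correspondence where $K^k$ remains saturated in $M_{k+1}^+$. A point of this part is a modification $M_k\subset M_k^+$,
together with an extension of $M_k^+$ by $K^k$. Hence
\begin{equation}\label{comm}
\on{Four}\circ\,\mathsf H^\circ=\mathsf H_k\circ\on{Four}.
\end{equation}
Indeed, both sides are given by the correspondence which classifies a section of $M_k\otimes K^{1-k}$, a modification
$M_k^+$, and an extension of $M_k^+$, with the same function $S$.

Stratify the complement of the open part by the set of points of $D'$ at which the section of $M_{k+1}^+$ vanishes. If $x$ is
such a point, the contribution of the stratum depends only on the push-out extension of $M_k$ by $K^k(x)$. So its Fourier
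transform is supported on the sections vanishing at $x$. Therefore
$\mathsf H^\circ F_{k+1}^+\to\mathsf H_{k+1}F_{k+1}^+$ becomes an isomorphism on $Y'_k$ after Fourier transform. Together with
(\ref{comm}), this defines $\mu_k$.

The locus $\cC_k$ is stable under $M_k\mapsto M_k^+$. Over it, (\ref{comm}) also holds for solutions, by \ref{ss:sol} (c); the
identification of sign systems for $\mathsf H_k$ is the one induced from $\mathsf H^\circ$. So $\mu_k$ identifies the two
solutions over $\cC_k$. By Lemma \ref{top}, it identifies them on all of $Y'_k$.

Finally, $\mathsf H_1$ is the pull-back along $D\mapsto D+D'$. So $\mu_1$ is an automorphism of $\sigma_{D'}\otimes\sigma^{(e)}$.
Since $\sigma^{(e)}$ is irreducible, it comes from an automorphism of $\sigma_{D'}$. \hfill\qed

\begin{prop}\label{one}
Let $\psi,\psi'\in\cH$ be Hecke eigenvectors with the same oper and equivalent balancings. Then $\psi_d$ and $\psi'_d$ are
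linearly dependent. If $\beta=0$ and $d$ is odd, then $\psi_d=0$.
\end{prop}

{\em Proof.} Let $D_0$ be a sum of distinct conjugate pairs, of large degree $e_0$. Then $b_{D_0}\neq0$. Let $d_0$ correspond to
$e_0$. Computing $W_{e+e_0}$ at $D+D_0$ in two ways, we get
$$
W_e(\psi_d)(D)\otimes\alpha_{e,D_0}(b_{D_0})=\pm\,\alpha_{e_0,D}(b_D)\otimes W_{e_0}(\psi_{d_0})(D_0).
$$
So there is a constant $\kappa$, independent of $D$, such that
\begin{equation}\label{sep}
W_e(\psi_d)(D)=\pm\,\kappa\,\alpha_{e_0,D}(b_D).
\end{equation}
An equivalence of balancings multiplies $b_D$ by $t^e$. Moreover $b_D=0$ if $\beta=0$ and $e$ is odd. The result follows from the
injectivity of $W_e$. \hfill\qed

\section{From balanced opers to eigenvectors}\label{s:ex}

\begin{prop}\label{exist}
For large $e$, there is a linear map from $\Sol(Y_n,F_n)$ to the flat sections of $V_D\otimes\sgn\eta^{(e)}$ on
$C^{(e)}_\circ(\RR)$, whose image contains $D\mapsto b_D$ for each balancing $b$ of $L$.
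\end{prop}

The proof occupies the next three subsections.

\subsection{Unfolding}

Let $\Bun_N$ be the stack of rank $n$ bundles $E_0$ with a complete flag whose $k$th graded piece is identified with $K^{n-k}$. Let
$S_1,\ldots,S_{n-1}$ be the functions on $\Bun_N$ given by the classes, in $H^1(C,K)$, of the extensions of consecutive pieces. Let
$\cQ=\Bun_N\times_{\Bun}\Mod^e$ be the stack of inclusions $E_0\subset E$. It is smooth, of dimension $m=\dim\Bun_N+ne$. The first step
of the flag defines a representable map $q:\cQ\to Y_n$. We pull $\cL$ back to $\cQ$ by $T=E/E_0$. Composing the Fourier transforms, we
get on $Y_n$
$$
F_n=q_!\big(\cL\otimes\CC_{\{\Imm S_1\geq0,\ldots,\Imm S_{n-1}\geq0\}}\big)[m].
$$

Let $\cZ$ be the topological stack which classifies a real point of $Y_n$ and a complex point of the fiber of $q$, with all
$\Imm S_k\geq0$. Set $\varepsilon'=\sgn(\cK\otimes K_{Y_n})$, and
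$$
\cF=D_!\big((\cL\otimes\varepsilon')|_\cZ\big)[m-e].
$$
This is a complex on $C^{(e)}(\CC)$. By Verdier duality, $\Sol(Y_n,F_n)=H^e(\cF)^*$.

Saturating the flag of $E_0$ in $E$, we get subbundles $\bar E_k$ and maps $\kappa_k:K^{n-k}\to E/\bar E_{k-1}$. Let $Z_k$ be the divisor of
zeros of $\kappa_k$, so that $\sum_kZ_k=D$. We call a point of $\cZ$ {\it relevant} if all the $\kappa_k$ are real and
$Z_1\leq\cdots\leq Z_n$.

\begin{lemma}\label{unf}
Only relevant points contribute to the stalks of $\cF$. The complex $\cF$ is supported on $C^{(e)}(\RR)$ and lies in degrees $\leq0$.
\end{lemma}

{\em Proof.} We use the following remark. Suppose that $\RR$ acts on a stratum, before the condition $\Imm S_k\geq0$ is imposed. Suppose that it
preserves the sheaf and the other $S_j$, and translates $\Imm S_k$. Then the stratum does not contribute, because $R\Gamma_c([0,\infty))=0$.

Fix $D$. The map $\kappa_1$ is real. Suppose that $\kappa_1,\ldots,\kappa_k$ are real and that $\kappa_{k+1}$ is not. Fix the real bundles
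$\bar E_k$ and $E/\bar E_k$, with these maps. Choose a general non-real point $y$. Reglue the extension $E$ at $y$ and $\bar y$ by a real
principal part $\xi$, with values in $\Hom(E/\bar E_k,\bar E_k)$. This does not change $T$ or the $S_j$ for $j\neq k$. It changes $S_k$ by the
sum of the residues of $\xi\circ\kappa_{k+1}$, projected to $\bar E_k/\bar E_{k-1}$. Since $\kappa_{k+1}$ is not real, this sum is non-real for
some $\xi$. By the remark, only points with all $\kappa_k$ real contribute. For these, $D$ is real.

Now fix $E$ and the real $\kappa_k$. Let $\Lambda$ be the complex variety of all subsheaves $E_0$ which give rise to them. Suppose that at a point
$x$, with coordinate $z$, the multiplicity of $Z_k$ exceeds that of $Z_{k+1}$ by $a>0$. Choose a basis of $E$ near $x$ adapted to the flag, and let
$e_{k,k+1}$ be the matrix unit. The automorphisms $1+cz^{a-1}e_{k,k+1}$ of the completion of $E$ at $x$ act on $\Lambda$. They preserve $T$ up to
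isomorphism and fix $S_j$ for $j\neq k$. They add a nonzero multiple of $c\in\CC$ to $S_k$. So the remark applies again.

Set $z_k=\deg Z_k$. By Riemann--Roch, the real stack of all $(E,\kappa_k)$ with given $Z_k$ has dimension
$\dim\Bun_N-\sum_k(n+1-2k)z_k$. On $\Lambda$, the sheaf $\cL$ is a summand of the direct image of a sheaf from the variety of complete chains between
$E$ and $E_0$. A step of such a chain which lowers the $k$th graded piece varies in an affine space of dimension $n-k$. So this variety has complex
dimension $\sum_k(n-k)z_k$. The cohomology with compact support therefore vanishes above the degree
$$
\dim\Bun_N-\sum_k(n+1-2k)z_k+2\sum_k(n-k)z_k=m-e.
$$
\hfill\qed

\medskip

Set $\cF^0=\cH^0(\cF)$. On the $e$-dimensional manifold $C^{(e)}(\RR)$, we get
\begin{equation}\label{sheaf}
\Sol(Y_n,F_n)=H^e(\cF^0)^*=\Hom(\cF^0,\ori_{C^{(e)}}).
\end{equation}
Removing a closed subset of codimension $2$ does not change $H^e_c$. So in (\ref{sheaf}) we need only consider $C^{(e)}_\circ(\RR)$ and the {\it walls}
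$D=2x+D'$, where $x$ is real and $x+D'$ is multiplicity-free.

\subsection{Signs}

Let $q':\cQ\to\Coh'_1$ be given by the quotient of $E$ by the first $n-1$ steps of the flag of $E_0$. The relative tangent complexes of $q$ and $q'$ have
graded pieces $R\Hom(K^{k-1},M_k)$ and $R\Hom(M_k,K^k)[1]$, for $1\leq k<n$. These are Serre dual, so $K_q\simeq K_{q'}^{-1}$. Hence $K_{Y_n}$ and
$K_{\Coh'_1}$ have the same sign system on $\cQ(\RR)$.

Sign systems on $\Bun_N(\RR)$ are trivial. So by (\ref{root}), $\cK$ has the same sign system as $K_\cQ\otimes K_{C^{(e)}}\otimes\eta^{(e)}$. Therefore
\begin{equation}\label{sign}
\varepsilon'\simeq\ori_\cQ\otimes\sgn\eta^{(e)}\otimes\theta\quad\text{on }\cQ(\RR),\qquad
\theta=\sgn(K_{\Coh'_1}\otimes K_{C^{(e)}}^{-1}).
\end{equation}
The system $\theta$ is tautologically trivial on the open substack $C^{(e)}\subset\Coh'_1$.

We will need $\theta$ in degree $2$, near $2x$. There $\Coh'_1$ is the quotient by $GL_2$ of the space of pairs $(X,v)$ of a matrix and a covector. The open
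substack $C^{(2)}$ is defined by $\vartheta=\det(v,vX)\neq0$. The form $dX\,dv$ transforms by the determinant. Its ratio to the volume form of $C^{(2)}$ is a
semi-invariant unit on $\{\vartheta\neq0\}$, hence a constant multiple of $\vartheta$. So $\theta$ is the system $\sgn\det$ on
$\mathfrak{gl}_2(\RR)/GL_2(\RR)$, and its tautological trivialization is $\sgn\vartheta$.

Let $\cQ^\sat\subset\cQ$ be the open substack $\{Z_n=D\}$. The map $\cQ^\sat(\RR)\to C^{(e)}(\RR)$ is a tower of stacks of the form $A^1/A^0$, of total
relative dimension $m-e$. On it, $\cL$ is the pull-back of $\sigma^{(e)}$. By (\ref{sign}), its contribution to $\cF$ is
\begin{equation}\label{gen}
\sigma^{(e)}\otimes\sgn\eta^{(e)}\otimes\ori_{C^{(e)}}.
\end{equation}
Over $C^{(e)}_\circ(\RR)$ there are no other relevant points, so $\cF$ equals (\ref{gen}) there. The restriction of (\ref{sheaf}) to this open set is the linear
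map of Proposition \ref{exist}.

\subsection{Crossing a wall}

It remains to show that $D\mapsto b_D$ extends, as a morphism $\cF^0\to\ori$, across a wall $2x+D'$. Near this divisor,
$$
\cL=\big(S^2\sigma_x\otimes\CC\ \oplus\ \Lambda^2\sigma_x\otimes\cL^-\big)\otimes\sigma_{D'},
$$
where $\cL^-$ is the sign component of the Grothendieck--Springer sheaf of $\mathfrak{gl}_2$. The sheaf $\cF$ splits accordingly, and the proof of Lemma
\ref{unf} applies to each summand.

By (\ref{bal}), the symmetric component of $b_D$ is the same tensor $\beta\otimes\beta\otimes b_{D'}$ on both sides of the wall. Its antisymmetric component is zero
on the side where the two points are real. We treat the two components separately.

\medskip\noindent{\it (a) The symmetric component.}
Besides $\cQ^\sat(\RR)$, there is one relevant stratum over the wall, namely $Z_{n-1}=x$, $Z_n=x+D'$. Here $\Lambda$ is an affine line: near $x$, $E_0$ is spanned by
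$$
e_1,\ \ldots,\ e_{n-2},\ ze_{n-1},\ ze_n+ce_{n-1},\qquad c\in\CC .
$$
The function $S_{n-1}$ is a nonconstant affine function of $c$, and the other $S_j$ are constant. The symmetric summand of $\cL$ is a constant sheaf. So this stratum
does not contribute to it. The symmetric summand of $\cF$ is therefore given by (\ref{gen}) on the wall as well. It is a local system, and the symmetric component of
$b_D$ extends.

\medskip\noindent{\it (b) The antisymmetric component.}
By Lemma \ref{unf}, we may replace $\cQ$ by the open substack $\cQ^x$ where $Z_1,\ldots,Z_{n-1}$ are supported near $x$. On $\cQ^x(\RR)$, the system $\theta$ is pulled
back from the system $\sgn\det$ on $\mathfrak{gl}_2(\RR)/GL_2(\RR)$.

On the regular semisimple locus, $\cL^-$ is the sign system of the orderings of the eigenvalues. Define an equivariant morphism $\cL^-\to\sgn\det$ there as follows. It
is zero on hyperbolic matrices. On an elliptic matrix $X$, order the eigenvalues so that the first is in the upper half-plane, and send the corresponding generator to
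$\sgn\vartheta(X,v)$. This sign does not depend on $v\neq0$.

This morphism extends to $\mathfrak{gl}_2(\RR)/GL_2(\RR)$. Indeed, $\cH^0(\cL^-)$ is extended by zero from the regular semisimple locus. The only other cohomology sheaf is
$\cH^2(\cL^-)$, the constant sheaf on the scalar matrices, which have codimension $3$. So the obstruction lies in $\Ext^3(\cH^2(\cL^-),\sgn\det)$. This is the space of
$GL_2(\RR)$-invariants in $\ori(\mathfrak{sl}_2(\RR))\otimes\sgn\det$. It is zero, since $GL_2(\RR)$ preserves the orientation of $\mathfrak{sl}_2(\RR)$.

By (\ref{sign}), we obtain a morphism $\cL^-\otimes\varepsilon'\to\ori_\cQ$ on $\cQ^x(\RR)$, after trivializing $\sgn\eta^{(e)}$ locally. Now $\cQ^x(\RR)$ is closed in the
corresponding part of $\cZ$. Restricting to it and applying the trace map $D_!\ori_\cQ[m-e]\to\ori_{C^{(e)}}$, we get a morphism
$$
D_!\big((\cL^-\otimes\varepsilon')|_\cZ\big)[m-e]\to\ori_{C^{(e)}}
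$$
defined across the wall. In terms of (\ref{gen}), it is zero on the side of real pairs and a generator on the side of conjugate pairs. So the antisymmetric component of $b_D$
extends. This ends the proof of Proposition \ref{exist}. \hfill\qed

\subsection{Proof of Theorem \ref{main}}

For an oper $L$ and a class of balancings $b$, let $\cH_d(L,b)$ be the span of the degree $d$ components of all Hecke eigenvectors in $\cH$ with these invariants. By
Propositions \ref{spec} and \ref{nec}, these spaces span a dense subspace of $\cH_d$.

If $\zeta^{2n}=1$, replacing $(\psi_d)$ by $(\zeta^d\psi_d)$ replaces the balancing by an equivalent one. So $\cH_d(L,b)$ lies in the sum of the eigenspaces with invariants
$(L,b)$. Hence these spaces are mutually orthogonal. By Proposition \ref{one}, they have dimension $\leq1$, and they vanish unless $(L,b)\in P_d$.

The space $\oplus_d\cE_L^d$ is finite-dimensional by (\ref{ident}), and stable under the $H_D$ by $(*)$. By Proposition \ref{spec}, it lies in $\cH$ and is spanned by
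eigenvectors. So $\cE_L^d=\oplus_b\cH_d(L,b)$.

Let $b_1,\ldots,b_s$ be inequivalent balancings with $(L,b_i)\in P_d$. They are distinct points of a weighted projective space, in which the coordinates of $\beta$ have weight $1$
and those of $B$ have weight $2$. As $D$ varies, the coordinates of $b_D$ span the monomials of weighted degree $e$. For $e$ large and even, the $b_i$ impose independent conditions
on these monomials. The same is true for $e$ large and odd, on multiplying by a linear form in $\beta$ which vanishes at no $b_i$. So the sections $D\mapsto(b_i)_D$ are linearly
independent.

By Proposition \ref{exist}, (\ref{ident}) and periodicity, $\dim\cE_L^d\geq s$. Therefore $L$ has finitely many classes of balancings in $P_d$, and each space $\cH_d(L,b)$ with
$(L,b)\in P_d$ is a line. This proves 1) and 2).

Each class belongs to $P_0$, so it is the class of an eigenvector $\psi$. Let $\Phi_b$ be its eigenvalue. As $H_D$ is normal, we have both $H_D\psi_{d+e}=\Phi_b(D)\psi_d$ and
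$H_D^*\psi_d=\overline{\Phi_b(D)}\psi_{d+e}$. So $\|\psi_{d+e}\|=\|\psi_d\|$ if $e$ is even, and for all $e$ if $\beta\neq0$. Normalizing $\psi_0$, we get 3). \hfill\qed

\section{Relation with earlier works}\label{s:rel}

\subsection{Separation of variables}

In \cite{ER}, separation of variables is an isomorphism of algebras. Here it is the injection $W_e$, defined on eigenfunctions, and (\ref{sep}) expresses each eigenfunction through a
product of solutions of the oper equation. Over $\RR$, two separated variables can collide and become complex conjugate. Condition (\ref{bal}) is the boundary condition at such a
collision. We do not address the conjecture of \cite{ER} on quantized fraction fields.

The computation of Section \ref{s:ex} is modelled on Flicker's unfolding of Galois periods of $GL_n$ \cite{Fl}, with $\CC(C)/\RR(C)$ as the quadratic extension. A geometric unfolding of the
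Rankin--Selberg integral is due to Lysenko \cite{Ly}.

\subsection{The works of Gaiotto--Witten and Etingof--Frenkel--Kazhdan}

If $C(\RR)=\emptyset$, a balancing is a symmetric isomorphism between $V_L^*$ and the pull-back of $V_L$ by complex conjugation. This is a descent of the monodromy to the non-orientable quotient
surface, with values in $GL_n\rtimes\ZZ/2$. So Theorem \ref{main} gives, for the split group $GL_n$, a description of the kind predicted in \cite{GW}.

The word ``balanced'' is taken from \cite{EFK2,EFK3}, where it is used in rank $2$. For $n=2$ and $\beta\neq0$ on an oval, our condition makes the monodromy along this oval unipotent up to sign. In
higher rank it takes a different form. For instance, if $n$ is odd, Lemma \ref{nondeg} forces $\beta\neq0$ on each oval. Along the oval, $V_L$ is then the sum of the line spanned by $\beta$ and of a
symplectic local system of rank $n-1$.

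We have not treated quaternionic or unitary forms, or curves with marked points.

\end{document}
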